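\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stability of Sobolev inequalities for Markov semigroups]{Stability of Sobolev inequalities for Markov semigroups and on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a sharp Sobolev inequality for an arbitrary Dirichlet form holds with a remainder term that is a power of the distance to the optimizers, as soon as optimizing sequences are precompact up to symmetries. The same is true for the Hardy--Littlewood--Sobolev inequalities of all orders and all exponents associated with a symmetric Markov semigroup. No regularity of the space and no information about the optimizers is needed, and the best power is determined by finitely many analytic functions of finitely many variables. As a consequence, we answer the question of Br\'ezis and Lieb for the Folland--Stein inequalities on every Carnot group.
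\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Motivation}

Br\'ezis and Lieb \cite{BrLi} asked whether the deficit in the sharp Sobolev inequality controls the distance to the set of optimizers. On $\R^d$ it controls the square of this distance, by a theorem of Bianchi and Egnell \cite{BiEg}. Their proof uses the explicit form of the optimizers and of the spectrum of the Hessian. So do its extensions to fractional orders \cite{ChFrWe} and to the Heisenberg group and some of its relatives \cite{Lo,LiZh}.

For most Sobolev inequalities this information is not available, and the quadratic bound may be false. Frank \cite{Fr} showed that the best power on $\Sph^1(1/\sqrt{d-2})\times\Sph^{d-1}$ is four. He iterates the argument of Bianchi and Egnell along the zero modes of the Hessian until a positive term appears. In general one would like to know that such a term has to appear, that is, that \emph{some} power of the distance is controlled.

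For the Yamabe problem on closed smooth manifolds this was proved by Engelstein, Neumayer and Spolaor \cite{EnNeSp}. Following Simon \cite{Si} and Chodosh, Engelstein and Spolaor \cite{ChEnSp}, they reduce the problem to an analytic function of finitely many variables and apply the \L ojasiewicz inequality. The method has since been adapted to other Sobolev inequalities on closed manifolds \cite{NoPa}, to $Q$-curvature \cite{AnKoRaWe}, to manifolds with boundary \cite{BoCaVa,LiYu} and to the fractional Yamabe problem \cite{AiBo}. In these works the energy is quadratic and the space is smooth and compact. The last two properties matter because $t\mapsto|t|^q$ is in general not analytic at zero. One needs optimizers that are bounded above and away from zero, and a Schauder theory for the linearized equation. On a noncompact or singular space, however, optimizers typically vanish at infinity or blow up at the singularities.

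In this paper we show that smoothness, compactness of the space and the quadratic form of the energy can all be dispensed with. What is needed is a maximum principle.

\subsection{Main results}

Throughout, $(X,\mu)$ is a $\sigma$-finite measure space, functions are real-valued and $r'=r/(r-1)$.

Let $2<q<\infty$ and let $H\neq\{0\}$ be a Hilbert space, with norm $\|\cdot\|$, that is continuously embedded in $L^q(X)$. Let $S$ be the best constant in
\begin{equation}\label{eq:sob}
\|u\|^2\geq S\|u\|_q^2 \,,
\end{equation}
and let $\mathcal Q$ be the set of all $u\in H$ for which equality holds. Our only structural assumption is the first Beurling--Deny condition,
\begin{equation}\label{eq:bd}
|u|\in H \quad\text{and}\quad \|\,|u|\,\|\leq\|u\| \qquad\text{for all}\ u\in H \,.
\end{equation}
A \emph{symmetry} of \eqref{eq:sob} is a linear isometry of $L^q(X)$ onto itself that restricts to a unitary operator on $H$. We say that optimizing sequences are \emph{precompact up to symmetries} if for every normalized sequence $(u_n)$ whose deficit tends to zero there are symmetries $\gamma_n$ such that $(\gamma_nu_n)$ has a convergent subsequence.

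\begin{theorem}\label{main}
Assume \eqref{eq:bd} and that optimizing sequences for \eqref{eq:sob} are precompact in $H$ up to symmetries. Then there are $\alpha\geq2$ and $c>0$ such that for all $0\neq u\in H$,
\begin{equation}\label{eq:main}
\|u\|^2-S\|u\|_q^2\geq c\,\inf_{Q\in\mathcal Q}\frac{\|u-Q\|^\alpha}{\|u\|^{\alpha-2}} \,.
\end{equation}
Among these $\alpha$ there is a smallest one, and it is rational.
\end{theorem}

\emph{Remarks.} (a) Condition \eqref{eq:bd} holds for Dirichlet forms, local or not, and is preserved when a potential is added, as long as the form remains positive.\\
(b) The compactness assumption holds if the embedding is compact. In problems of Yamabe type it follows in the usual way from the lemma of \cite{BrLi0} when the Yamabe constant is positive and strictly smaller than its local counterpart. Thus the theorem contains the positive case of the stability inequality in \cite{EnNeSp} and, under this strict inequality, extends it to CR manifolds \cite{JeLe0} and stratified spaces \cite{AkCaMa}.\\
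(c) Without \eqref{eq:bd} the theorem is false, even if $\dim H=2$; see Remark \ref{counter}.

\medskip

Our second result concerns derivatives of any order, measured in any $L^p$. Let $L\geq0$ be a self-adjoint operator in $L^2(X)$ whose semigroup is (sub-)Markovian, that is, $0\leq h\leq1$ implies $0\leq e^{-tL}h\leq1$. Assume that, for some $d>0$,
\begin{equation}\label{eq:ultra}
\|e^{-tL}\|_{1\to\infty}\leq Ct^{-d/2} \qquad\text{for all}\ t>0 \,.
\end{equation}
By a theorem of Varopoulos \cite{Va} (see also \cite[Chapter II]{VaSaCo}), the operator
$$
L^{-s/2}:=\frac1{\Gamma(s/2)}\int_0^\infty t^{s/2-1}e^{-tL}\,dt
$$
satisfies the Hardy--Littlewood--Sobolev inequality
\begin{equation}\label{eq:hls}
\|h\|_p^p\geq S\,\|L^{-s/2}h\|_q^p
\qquad\text{if}\quad 1<p<q<\infty \,,\quad \frac1p-\frac1q=\frac sd \,.
\end{equation}
Again $S$ denotes the best constant, and $\mathcal M\subset L^p(X)$ is the set where equality holds. A symmetry is now a linear isometry of $L^p(X)$ onto itself that preserves the right side of \eqref{eq:hls}.

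\begin{theorem}\label{main2}
Assume \eqref{eq:ultra} and that optimizing sequences for \eqref{eq:hls} are precompact in $L^p(X)$ up to symmetries. Then there are $\alpha\geq\max\{2,p\}$ and $c>0$ such that for all $0\neq h\in L^p(X)$,
$$
\|h\|_p^p-S\,\|L^{-s/2}h\|_q^p\geq c\,\inf_{f\in\mathcal M}\frac{\|h-f\|_p^\alpha}{\|h\|_p^{\alpha-p}} \,.
$$
Among these $\alpha$ there is a smallest one, and it equals $\max\{2,p,\beta\}$ for a rational number $\beta$.
\end{theorem}

\emph{Remarks.} (a) The number $\beta$ is the largest \L ojasiewicz exponent of finitely many analytic functions. If $\mu$ has no atoms, then no $\alpha<\max\{2,p\}$ is possible; see Remark \ref{optimality}. Two reasons for non-quadratic stability are distinguished in \cite{Fr}, namely zero modes and the weak convexity of $L^p$ for $p>2$, the latter as in \cite{FiZh}. The theorem shows that for \eqref{eq:hls} there is no third one.\\
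(b) The number $d$ need not be a geometric dimension. If $L$ is bounded below by a positive constant, then \eqref{eq:ultra} persists when $d$ is increased, so subcritical inequalities are included.

\medskip

Finally, let $\G$ be a Carnot group of homogeneous dimension $d$, with Haar measure. Let $X_1,\ldots,X_m$ be a basis of the first layer of its Lie algebra and $L=-\sum_jX_j^2$. In this case \eqref{eq:hls} is the Folland--Stein inequality \cite{Fo}
$$
\|L^{s/2}u\|_p^p\geq S\|u\|_q^p \,,\qquad u\in\dot S^{s,p}(\G):=L^{-s/2}L^p(\G) \,.
$$
We denote its set of optimizers by $\mathcal Q$.

\begin{theorem}\label{main3}
Let $\G$ be any Carnot group, $1<p<\infty$, $0<s<d/p$ and $q=dp/(d-sp)$. Then there are $\alpha\geq\max\{2,p\}$ and $c>0$ such that for all $0\neq u\in\dot S^{s,p}(\G)$,
$$
\|L^{s/2}u\|_p^p-S\|u\|_q^p\geq c\,\inf_{Q\in\mathcal Q}\frac{\|L^{s/2}(u-Q)\|_p^\alpha}{\|L^{s/2}u\|_p^{\alpha-p}} \,.
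$$
There is a best possible $\alpha$, and it is rational or equal to $p$.
\end{theorem}

\emph{Remarks.} (a) Since $\|L^{1/2}u\|_2^2=\sum_j\|X_ju\|_2^2$, the case $p=2$, $s=1$ answers the question of Br\'ezis and Lieb for the horizontal gradient on every Carnot group with $d\geq3$. In this case optimizers are known to exist \cite{GaVa}, but they have been identified only on special groups, such as the Heisenberg group \cite{JeLe,FrLi}. To our knowledge, remainder terms were previously known only where the optimizers are explicit.\\
(b) We do not compute $\alpha$ for a given group, and $c$ is not explicit. For $p\neq2$ our results concern $\|L^{s/2}u\|_p$ and say nothing about the sharp inequality for the $L^p$ norm of the gradient.

\medskip

The proofs begin by dividing by an optimizer. This is Doob's transformation or, in geometric terms, a conformal change. For Dirichlet problems on regular domains, related weighted and relative norms were used in \cite{FeSi,ChMcSe}. Our main point is that \emph{after this division a power of the linearized operator always maps $L^2$ into $L^\infty$}, however irregular the space and the optimizer may be. This replaces Schauder theory and makes the reduction of \cite{Si,EnNeSp} possible in the algebra $L^\infty$. In Section 2 we carry out the reduction for general positivity preserving operators and deduce Theorem \ref{main}. Sections 3 and 4 contain the additional arguments needed for Theorems \ref{main2} and \ref{main3}.

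\section{Proof of Theorem \ref{main}}

Let $1<p<q<\infty$ and let $T:L^p(X)\to L^q(X)$ be a positivity preserving operator of norm one. We set
$$
D(h):=\|h\|_p^p-\|Th\|_q^p \,,\qquad \mathcal M:=\{h\in L^p(X):\ D(h)=0\} \,.
$$
We call $\alpha$ \emph{admissible for $T$} if there is a $c>0$ such that $D(h)\geq c\dist(h,\mathcal M)^\alpha$ whenever $\|h\|_p=1$.

Let $f\in\mathcal M$ with $\|f\|_p=1$. Then $|Tf|=T|f|$, so $Tf_+$ and $Tf_-$ have disjoint supports and $1\leq\|f_+\|_p^q+\|f_-\|_p^q$. Since $q>p$, the function $f$ does not change sign. Assume that $f\geq0$ and let $g:=(Tf)^{q-1}$. Since $1=\int f\,T^*g\,d\mu\leq\|T^*g\|_{p'}\leq1$, we have equality in H\"older's inequality, and therefore
\begin{equation}\label{eq:el}
Tf=g^{q'-1} \,,\qquad T^*g=f^{p-1} \,.
\end{equation}
We introduce the probability measures $d\nu:=f^p\,d\mu$ and $d\sigma:=g^{q'}d\mu$ and the operators
$$
Pv:=\frac{T(fv)}{Tf} \,,\qquad P^*w:=\frac{T^*(gw)}{T^*g} \,.
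$$
Then $P:L^p(\nu)\to L^q(\sigma)$ has norm one and $P^*$ is its adjoint. Both operators preserve positivity and map $1$ to $1$. They are therefore contractions between the corresponding $L^r$ spaces for all $1\leq r\leq\infty$.

We call the optimizer $f$ \emph{regular} if there are $C,\kappa>0$ such that at least one of the bounds
\begin{equation}\label{eq:regular}
\|P\1_A\|_\infty\leq C\,\nu(A)^\kappa \,,\qquad \|P^*\1_A\|_\infty\leq C\,\sigma(A)^\kappa
\end{equation}
holds for all measurable sets $A$.

\begin{lemma}\label{smoothing}
Let $f$ be regular and $K:=P^*P$. Then some power of $K$ maps $L^2(\nu)$ boundedly into $L^\infty(\nu)$. In particular, $K$ is compact in $L^2(\nu)$ and its eigenfunctions with nonzero eigenvalue are bounded.
\end{lemma}

\begin{proof}
Fix $r_0>\max\{2,1/\kappa\}$. If $\|v\|_{r_0}=1$, then $|v|\leq1+\sum_{j\geq0}2^{j+1}\1_{\{|v|>2^j\}}$, and the $j$-th set has measure at most $2^{-jr_0}$. By \eqref{eq:regular}, one of $P$ and $P^*$ maps $L^{r_0}$ into $L^\infty$, and hence so does $K$.

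Next, we interpolate the $L^p\to L^q$ bound for $P$ with its bounds on $L^1$ and $L^\infty$. This gives an $\eta>0$ such that $P$, and hence $K$, maps $L^r$ into $L^{r+\eta}$ for all $2\leq r\leq r_0$. The first assertion follows by iteration. The second one follows since $K$ is self-adjoint and since, on a probability space, a bounded operator from $L^2$ to $L^\infty$ is Hilbert--Schmidt.
\end{proof}

The following lemma is the finite dimensional reduction. The functional $D$ need not be twice differentiable on $L^p$. In the spirit of \cite{FiZh}, we therefore measure remainders by means of
$$
\omega_r(t):=t^2(1+|t|)^{r-2} \,.
$$
For $r>1$, $\frac12\leq b\leq\frac32$ and $t,t_1,t_2\in\R$ we have, with constants depending only on $r$,
\begin{equation}\label{eq:omega}
|b+t|^r-b^r-rb^{r-1}t\sim\omega_r(t) \,,\qquad \omega_r(t_1+t_2)\lesssim\omega_r(t_1)+\omega_r(t_2) \,.
\end{equation}

\begin{lemma}\label{reduction}
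Let $f$ be regular. Then there are a finite dimensional space $N\subset L^\infty(\nu)$ with orthogonal projection $\Pi$, a closed ball $B\subset N$ centered at zero, and an $L^\infty(\nu)$-valued map
$$
\xi\mapsto v_\xi=1+\xi+\psi(\xi) \,,\qquad \Pi\psi(\xi)=0 \,,\qquad \|\psi(\xi)\|_\infty=\mathcal O(|\xi|^2) \,,
$$
such that $v_\xi$ and $F(\xi):=D(fv_\xi)$ are analytic in a neighborhood of $B$. Moreover, there are $c,\delta>0$ such that if $\|h-f\|_p<\delta$, then $\xi:=\Pi(h/f-1)$ belongs to $B$ and
\begin{equation}\label{eq:reduction}
D(h)\geq F(\xi)+c\,\|h-fv_\xi\|_p^{\max\{2,p\}} \,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $0<\epsilon<(p-1)/(q-1)$, to be chosen below depending only on $p$ and $q$. Let $\Pi$ be the spectral projection of $K$ for the interval $(\epsilon,1]$ and let $N$ be its range. By Lemma \ref{smoothing}, $N$ is a finite dimensional subspace of $L^\infty(\nu)$, so $\Pi$ is bounded from $L^1(\nu)$ to $L^\infty(\nu)$. Note that $1\in N$.

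For $v=1+\xi+\psi$ with $\xi\in N$ and $\psi\in L^\infty(\nu)\cap\ker\Pi$, consider the equation
\begin{equation}\label{eq:ls}
(1-\Pi)\left(v^{p-1}-\|Pv\|_q^{p-q}\,P^*\big((Pv)^{q-1}\big)\right)=0 \,.
\end{equation}
By the binomial series, the left side is an analytic map into $L^\infty(\nu)\cap\ker\Pi$ as long as $\|v-1\|_\infty<1$. At $v=1$ it vanishes, its derivative with respect to $\xi$ is zero, and its derivative with respect to $\psi$ is $(p-1)-(q-1)K$. By Lemma \ref{smoothing}, $\|K^n\psi\|_\infty\lesssim\epsilon^n\|\psi\|_\infty$ uniformly in $n$ if $\Pi\psi=0$. Hence the latter derivative is invertible by a Neumann series.

The analytic implicit function theorem yields a solution $\psi(\xi)=\mathcal O(|\xi|^2)$. We choose $B$ so small that $\|v_\xi-1\|_\infty\leq\frac12$ in a neighborhood of $B$. Then $F(\xi)=\|v_\xi\|_p^p-\|Pv_\xi\|_q^p$ is analytic there.

\medskip

\emph{Step 2.} Given $h$ close to $f$, we write $h=fv+h_0$ with $h_0:=h\1_{\{f=0\}}$. The function $T(fv)$ vanishes on $\{g=0\}$. This is clear for bounded $v$ and follows in general by approximation. The function $Th_0$ vanishes on $\{g>0\}$, since $\int g\,T|h_0|\,d\mu=\int f^{p-1}|h_0|\,d\mu=0$. Therefore
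$$
\|h\|_p^p=\|v\|_p^p+\|h_0\|_p^p \,,\qquad \|Th\|_q^q\leq\|Pv\|_q^q+\|h_0\|_p^q \,.
$$
Let $\xi:=\Pi(v-1)$ and $\phi:=v-v_\xi$. Then $\Pi\phi=0$, and $|\xi|+\|\phi\|_p+\|h_0\|_p\to0$ as $h\to f$. Since $t\mapsto t^{p/q}$ is concave,
$$
\|Th\|_q^p\leq\|Pv_\xi\|_q^p+\frac pq\,\|Pv_\xi\|_q^{p-q}\left(\|Pv\|_q^q-\|Pv_\xi\|_q^q+\|h_0\|_p^q\right).
$$
We expand $\|v\|_p^p$ and $\|Pv\|_q^q$ using \eqref{eq:omega}, with $b=v_\xi$ and $b=Pv_\xi$, respectively. The terms linear in $\phi$ cancel by \eqref{eq:ls} and $\Pi\phi=0$. With $m:=\int\omega_p(\phi)\,d\nu$ we obtain
\begin{equation}\label{eq:expansion}
D(h)\geq F(\xi)+c_0\,m-C_0\int\omega_q(P\phi)\,d\sigma+\|h_0\|_p^p-C_0\|h_0\|_p^q \,,
\end{equation}
where $c_0,C_0>0$ depend only on $p$ and $q$. Note that $m\to0$ as $h\to f$.

\medskip

\emph{Step 3.} We claim that, with $C_1$ depending only on $p$ and $q$,
\begin{equation}\label{eq:modular}
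\int\omega_q(P\phi)\,d\sigma\leq C_1\epsilon\,m+o(m) \qquad\text{as}\ m\to0 \,.
\end{equation}
Let $\phi_1:=\phi\1_{\{|\phi|\leq1\}}$ and $\phi_2:=\phi-\phi_1$. Then
\begin{equation}\label{eq:split}
\|\phi_1\|_2^2\lesssim m \qquad\text{and}\qquad \|\phi_2\|_r^r\lesssim m\quad\text{for}\ 1\leq r\leq p \,.
\end{equation}
By \eqref{eq:omega} we may treat the two parts separately. Since $|P\phi_1|\leq1$ and $\Pi\phi_1=-\Pi\phi_2$,
$$
\int\omega_q(P\phi_1)\,d\sigma\lesssim\int\phi_1\,K\phi_1\,d\nu\leq\epsilon\|\phi_1\|_2^2+\|\Pi\phi_2\|_2^2 \,,
$$
and the last term is $\mathcal O(\|\phi_2\|_1^2)=\mathcal O(m^2)$.

If $q\leq2$, then $\omega_q(t)\leq|t|^q$, so the contribution of $\phi_2$ is at most $\|\phi_2\|_p^q\lesssim m^{q/p}$. If $q>2$, then $\omega_q(t)\lesssim t^2+|t|^q$ and we also have to bound $\|P\phi_2\|_2^2$. By interpolation between $L^1\to L^1$ and $L^p\to L^q$, the operator $P$ maps $L^r$ into $L^2$ for some $r<\min\{2,p\}$. Thus $\|P\phi_2\|_2^2\lesssim m^{2/r}=o(m)$. This proves \eqref{eq:modular}.

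We now fix $\epsilon$ with $C_0C_1\epsilon\leq c_0/2$. For small $\delta$, \eqref{eq:expansion} and \eqref{eq:modular} give
$$
D(h)\geq F(\xi)+\tfrac14c_0\,m+\tfrac12\|h_0\|_p^p \,.
$$
If $p\geq2$, then $m\geq\|\phi\|_p^p$. If $p<2$, then \eqref{eq:split} gives $\|\phi\|_p\lesssim m^{1/2}+m^{1/p}\lesssim m^{1/2}$. Since $h-fv_\xi=f\phi+h_0$, we arrive at \eqref{eq:reduction}.
\end{proof}

In the next lemma, symmetries are the linear isometries of $L^p(X)$ onto itself that preserve $D$.

\begin{lemma}\label{global}
Assume that every nonnegative normalized optimizer of $T$ is regular and that optimizing sequences are precompact up to symmetries. Then there is a rational number $\beta$ such that $\alpha\geq\max\{2,p\}$ is admissible for $T$ if and only if $\alpha\geq\beta$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix a nonnegative normalized optimizer $f$. In the notation of Lemma \ref{reduction}, let $Z:=\{\zeta\in B:\ F(\zeta)=0\}$. The functions $fv_\zeta$ with $\zeta\in Z$ belong to $\mathcal M$ and, by \eqref{eq:reduction}, every element of $\mathcal M$ at distance less than $\delta$ from $f$ is of this form. Let $B_0\subset B$ be a concentric closed ball on which $\|fv_\xi-f\|_p\leq\delta/3$. The map $\xi\mapsto fv_\xi$ is Lipschitz on $B$ and has the Lipschitz left inverse $h\mapsto\Pi(h/f-1)$. Consequently,
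\begin{equation}\label{eq:dist}
\dist(fv_\xi,\mathcal M)\sim\dist(\xi,Z) \qquad\text{for}\ \xi\in B_0 \,.
\end{equation}

We use the \L ojasiewicz inequality in the following precise form \cite{BoRi,BiMi}. If $F\not\equiv0$ on $B_0$, then there is a rational number $\beta_f$ such that
\begin{equation}\label{eq:loj}
F\gtrsim\dist(\cdot,Z)^\alpha\ \text{on}\ B_0 \qquad\text{if and only if}\qquad \alpha\geq\beta_f \,.
\end{equation}
(Indeed, $\min\{F(\xi):\ \xi\in B_0,\ \dist(\xi,Z)\geq t\}$ is a positive subanalytic function of small $t>0$, and so it is asymptotic to a multiple of a rational power of $t$.) If $F\equiv0$ on $B_0$, we put $\beta_f:=2$.

Choose $0<\delta_f\leq\delta$ such that $\|h-f\|_p<\delta_f$ implies $\xi=\Pi(h/f-1)\in B_0$. For such $h$ and for $\alpha\geq\max\{2,p,\beta_f\}$ it follows from \eqref{eq:reduction}, \eqref{eq:dist} and \eqref{eq:loj} that
\begin{equation}\label{eq:local}
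\dist(h,\mathcal M)^\alpha\lesssim\|h-fv_\xi\|_p^\alpha+\dist(\xi,Z)^\alpha\lesssim D(h) \,.
\end{equation}
Conversely, if $\alpha\geq2$ is admissible, then testing with $fv_\xi/\|fv_\xi\|_p$ and using \eqref{eq:dist} and \eqref{eq:loj} shows that $\alpha\geq\beta_f$.

\medskip

\emph{Step 2.} The symmetries form a group that contains $-1$ and preserves $D$ and $\dist(\cdot,\mathcal M)$. Consider the pseudometric $\rho(h,\tilde h):=\inf_\gamma\|\gamma h-\tilde h\|_p$, where $\gamma$ runs through this group. By assumption, the set of normalized optimizers is nonempty and sequentially compact with respect to $\rho$, and hence compact. It is therefore covered by finitely many sets $\{h:\ \rho(h,f_i)<\delta_{f_i}\}$ with $f_i\geq0$. Let $\beta:=\max_i\beta_{f_i}$.

If $\alpha\geq\max\{2,p,\beta\}$, then \eqref{eq:local} gives $\dist(h,\mathcal M)^\alpha\lesssim D(h)$ on the union of these sets. On the rest of the unit sphere, $D$ is bounded away from zero by the compactness assumption, while $\dist(h,\mathcal M)\leq1$. Thus $\alpha$ is admissible. The converse was shown in Step 1.
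\end{proof}

\begin{remark}\label{optimality}
If, in addition, $\mu$ has no atoms, then no $\alpha<\max\{2,p\}$ is admissible. Indeed, let $\|\phi\|_{L^p(\nu)}=1$ and let $t>0$ be small. The optimizers within distance $2t$ of $f$ are of the form $fv_\zeta$ with $|\zeta|\lesssim t$, and therefore
$$
\dist(f(1+t\phi),\mathcal M)\geq c\,t\,\|(1-\Pi)\phi\|_p-Ct^2 \,.
$$
For a bounded $\phi\in\ker\Pi$ we have $D(f(1+t\phi))=\mathcal O(t^2)$, which shows $\alpha\geq2$. For $\phi=\nu(A)^{-1/p}\1_A$ with $\nu(A)\to0$ we have $\Pi\phi\to0$ and $D(f(1+t\phi))\leq\|1+t\phi\|_p^p-1\to t^p$, which shows $\alpha\geq p$.
\end{remark}

We now turn to the setting of Theorem \ref{main}. After multiplying the norm of $H$ by a constant we may assume that $S=1$. We take $p:=q'$ and define $T:L^{q'}(X)\to H\subset L^q(X)$ by
$$
\langle Th,u\rangle=\int hu\,d\mu \qquad\text{for all}\ u\in H \,.
$$
Then
\begin{equation}\label{eq:chain}
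\|Th\|_q\leq\|Th\|\leq\|h\|_{q'} \,,
\end{equation}
and $T$, being the composition of the embedding with its adjoint, has norm one. Assumption \eqref{eq:bd} says that $\langle u_+,u_-\rangle\leq0$, that is,
\begin{equation}\label{eq:pospart}
\|u_+\|^2\leq\langle u,u_+\rangle \qquad\text{for all}\ u\in H \,.
\end{equation}
Taking $u=-Th$ with $h\geq0$, we see that $T$ preserves positivity.

\begin{lemma}\label{regularform}
Every nonnegative normalized optimizer $f$ of this operator $T$ is regular.
\end{lemma}

\begin{proof}
Let $Q:=Tf$. By \eqref{eq:chain} we have $\int fQ\,d\mu=\|Q\|^2=1=\|Q\|_q$. Hence $f=Q^{q-1}$ and $d\nu=d\sigma=Q^q\,d\mu$. We use Stampacchia's truncation method, with multiples of $Q$ in place of constants. Given $A$ and $t\geq0$, let
$$
u:=T(f\1_A) \,,\qquad w:=(u-tQ)_+ \,,\qquad A_t:=\{u>tQ\} \,.
$$
By \eqref{eq:pospart} and H\"older's inequality,
$$
\|w\|_q^2\leq\|w\|^2\leq\langle u-tQ,w\rangle=\int(\1_A-t)fw\,d\mu\leq\nu(A\cap A_t)^{1/q'}\|w\|_q \,.
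$$
For $\tau>t$ we have $w\geq(\tau-t)Q$ on $A_\tau$, and so
$$
(\tau-t)^q\,\nu(A_\tau)\leq\nu(A\cap A_t)^{q-1}\leq\nu(A)^{(q-2)/2}\,\nu(A_t)^{q/2} \,.
$$
Since $q/2>1$ and $\nu(A_0)\leq1$, the iteration lemma \cite[Lemme 4.1]{St} implies that $\nu(A_t)=0$ for $t=C_q\,\nu(A)^{(q-2)/(2q)}$. This is the first bound in \eqref{eq:regular}.
\end{proof}

It remains to pass from $T$ back to $H$. For general results on duality and stability we refer to Carlen \cite{Ca}.

\begin{proof}[Proof of Theorem \ref{main}]
If $Q\in\mathcal Q$ with $\|Q\|=1$, then $h_Q:=|Q|^{q-2}Q$ satisfies $Th_Q=Q$ and belongs to $\mathcal M$. Since $q'<2$, the space $L^{q'}$ has a quadratic modulus of convexity \cite{BaCaLi}. Therefore
\begin{equation}\label{eq:convex}
\|h-h_Q\|_{q'}^2\lesssim1-\int hQ\,d\mu=1-\langle Th,Q\rangle \qquad\text{if}\ \|h\|_{q'}=1 \,.
\end{equation}

If $\gamma$ is a symmetry of \eqref{eq:sob}, then its inverse adjoint $\tilde\gamma$ on $L^{q'}(X)$ satisfies $T\tilde\gamma=\gamma T$, so it is a symmetry for $T$. If $(h_n)$ is optimizing for $T$, then by \eqref{eq:chain} $(Th_n)$ is optimizing for \eqref{eq:sob}. After applying symmetries and passing to a subsequence, $Th_n\to Q\in\mathcal Q$, and then $h_n\to h_Q$ by \eqref{eq:convex}. In view of Lemma \ref{regularform}, we can thus apply Lemma \ref{global}. The theorem follows once we show that, for $\alpha\geq2$, inequality \eqref{eq:main} holds for some $c>0$ if and only if $\alpha$ is admissible for $T$.

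Assume that $\alpha$ is admissible, and let $\|u\|=1$ and $\|u\|_q=1-\epsilon$. Choose $h$ with $\|h\|_{q'}=1$ and $\langle Th,u\rangle=\int hu\,d\mu=1-\epsilon$. Then
$$
\|u-Th\|^2\leq2\epsilon \qquad\text{and}\qquad \|Th\|_q\geq\int h\,Th\,d\mu=\|Th\|^2\geq(1-\epsilon)^2 \,.
$$
Hence $D(h)\lesssim\epsilon$. By \eqref{eq:chain} we have $T\mathcal M\subset\mathcal Q$, and therefore
$$
\dist(u,\mathcal Q)\leq\sqrt{2\epsilon}+\dist(h,\mathcal M)\lesssim\epsilon^{1/\alpha} \,.
$$
This is \eqref{eq:main}.

Conversely, assume \eqref{eq:main}, and let $\|h\|_{q'}=1$ and $\|Th\|_q=1-\epsilon$ with small $\epsilon>0$. By \eqref{eq:chain} and \eqref{eq:main} there is a $Q\in\mathcal Q$ with $\|Q\|=1$ and $\|Th-Q\|\lesssim\epsilon^{1/\alpha}$. Then $1-\langle Th,Q\rangle\lesssim\epsilon^{2/\alpha}$, and \eqref{eq:convex} gives $\dist(h,\mathcal M)\lesssim\epsilon^{1/\alpha}$. Thus $\alpha$ is admissible.
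\end{proof}

\begin{remark}\label{counter}
Let $q>2$ not be an even integer. Then the Fourier coefficients of $|\cos t|^q$ at the frequencies $2n$ are nonzero and of order $|n|^{-q-1}$. Hence, for small $\eta>0$, there is a measure $\mu$ on the circle with a smooth positive density such that
$$
\int|\cos(t-\theta)|^q\,d\mu(t)=1-\eta\,e^{-1/\sin^2\theta} \qquad\text{for all}\ \theta \,.
$$
Let $H\subset L^q(\mu)$ be the space with orthonormal basis $\cos t$, $\sin t$. The optimizers in \eqref{eq:sob} are the multiples of $\cos t$, and the deficit vanishes there to infinite order. So \eqref{eq:main} fails for every $\alpha$.
\end{remark}

\section{Proof of Theorem \ref{main2}}

We have to show that optimizers of $T=L^{-s/2}$ are regular. The proof of Lemma \ref{regularform} does not apply, since there is no maximum principle for $s>2$ and since the measures $\nu$ and $\sigma$ are in general different. We will factor out one operator that does satisfy a maximum principle and use it first to compare the two measures.

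We begin with a normalization. For $0<\theta<1$ the semigroup generated by $L^\theta$ is sub-Markovian by subordination. It satisfies \eqref{eq:ultra} with $d/\theta$ in place of $d$, because one-sided stable laws have finite negative moments. We replace $L$ by a suitable multiple of $L^\theta$ with $\theta<s/2$. We may then assume that $T$ has norm one and that, for some real numbers $n>k>1$,
$$
T=L^{-k} \,,\qquad \|e^{-tL}\|_{1\to\infty}\leq Ct^{-n} \,,\qquad \frac1p-\frac1q=\frac kn \,.
$$
The operators $e^{-tL}$ and $L^{-\ell}$ extend to nonnegative measurable functions by monotone convergence. We abbreviate $G:=L^{-1}$. By Varopoulos's theorem,
\begin{equation}\label{eq:green}
G:L^r\to L^{r_1} \quad\text{is bounded for}\ 1<r<n \,,\qquad\text{where}\quad \frac1{r_1}:=\frac1r-\frac1n \,.
\end{equation}
A function $w\geq0$ is called \emph{supermedian} if $e^{-tL}w\leq w$ for all $t>0$. Positive constants are supermedian, and so is $Gh=\int_0^\infty e^{-tL}h\,dt$ for $h\geq0$.

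The next lemma contains Hedberg's inequality \cite{He} and the classical domination principle. We include the short proofs.

\begin{lemma}\label{potential}
{\rm (a)} Let $r\geq1$, $0<\ell<n/r$ and $0\leq h\in L^r$. If $h\leq w$ with $w$ supermedian, then
$$
L^{-\ell}h\lesssim w^{1-\ell r/n}\,\|h\|_r^{\ell r/n} \,.
$$
{\rm (b)} Let $0\leq h\in L^2$ and let $w$ be supermedian. If $Gh\leq w$ almost everywhere on $\{h>0\}$, then $Gh\leq w$ almost everywhere on $X$.
\end{lemma}

\begin{proof}
For (a) we integrate the bound $e^{-tL}h\leq\min\{w,Ct^{-n/r}\|h\|_r\}$ against $t^{\ell-1}\,dt$.

For (b) let $\epsilon>0$, $S_t:=e^{-t(L+\epsilon)}$, $u:=(L+\epsilon)^{-1}h$ and $\phi:=(u-w)_+\in L^2$. Since $u\leq Gh$, we have $h\phi=0$. Moreover,
$$
u=S_tu+\int_0^tS_\tau h\,d\tau\leq w+S_t\phi+\int_0^tS_\tau h\,d\tau \,.
$$
Subtracting $w$ and integrating against $\phi$, we obtain
$$
(1-e^{-\epsilon t})\|\phi\|_2^2\leq\int_0^t\int\phi\,S_\tau h\,d\mu\,d\tau \,.
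$$
We divide by $t$ and let $t\to0$ to find $\epsilon\|\phi\|_2^2\leq\int\phi h\,d\mu=0$. Thus $u\leq w$, and the assertion follows as $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{regularsemigroup}
Every nonnegative normalized optimizer $f$ of $T=L^{-k}$ is regular.
\end{lemma}

\begin{proof}
We set $a:=p$ and $b:=q'$. Since $T$ is symmetric, \eqref{eq:el} reads
$$
Tf=g^{b-1} \,,\qquad Tg=f^{a-1} \,,\qquad \|f\|_a=\|g\|_b=1 \,,\qquad \frac1a+\frac1b=1+\frac kn \,.
$$
These relations are invariant under exchanging $(f,a)$ with $(g,b)$, and this exchanges the two bounds in \eqref{eq:regular}. We may therefore assume that $b\leq a$, and we will prove the second bound.

With $a_1$ and $b_1$ as in \eqref{eq:green}, consider the supermedian functions
$$
\Phi:=Gf\in L^{a_1} \,,\qquad R:=Gg\in L^{b_1} \,,
$$
and the sets $E_j:=\{2^j\leq R<2^{j+1}\}$, $j\in\Z$, which have finite measure.

\medskip

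\emph{Step 1.} We claim that
\begin{equation}\label{eq:pointwise}
g^b\lesssim R^{b_1} \,.
\end{equation}
This plays the role of the comparison between the two components of a Lane--Emden system; see, e.g., \cite{So}.

We apply Lemma \ref{potential}(a) with $h=w=\Phi$, $r=a_1$ and $\ell=k-1$. Since $1/a_1-(k-1)/n=1/b'$, we get $g^{b-1}=L^{-(k-1)}\Phi\lesssim\Phi^{a_1/b'}$. The same argument applies to $R$, and so
\begin{equation}\label{eq:crossed}
g^b\lesssim\Phi^{a_1} \,,\qquad f^a\lesssim R^{b_1} \,.
\end{equation}
If $a=b$, then, since $T$ is positive semidefinite,
$$
0\leq\int(f-g)\,T(f-g)\,d\mu=-\int(f-g)(f^{a-1}-g^{a-1})\,d\mu \,.
$$
Thus $f=g$, and \eqref{eq:pointwise} follows from \eqref{eq:crossed}.

Now let $b<a$, so that $\vartheta:=b_1/a_1<1$. By \eqref{eq:crossed}, $f$ vanishes outside the union of the $E_j$, and $f\lesssim2^{jb_1/a}$ on $E_j$. Lemma \ref{potential}(a) with $\ell=1$, $r=a$ and a constant $w$ gives $G(f\1_{E_j})\lesssim2^{j\vartheta}$. On $E_j$ the right side is at most $2^{j\vartheta-j}R$. Lemma \ref{potential}(b) therefore yields
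$$
G(f\1_{E_j})\lesssim2^{j\vartheta}\min\{1,2^{-j}R\} \qquad\text{on}\ X \,.
$$
Since $0<\vartheta<1$, summation over $j\in\Z$ gives $\Phi\lesssim R^\vartheta$. Together with \eqref{eq:crossed}, this proves \eqref{eq:pointwise}.

\medskip

\emph{Step 2.} We show that, for some $\eta>0$,
\begin{equation}\label{eq:decay}
\sigma(E_j)\lesssim2^{-\eta|j|} \qquad\text{for all}\ j\in\Z \,.
\end{equation}
The argument is of Br\'ezis--Kato type \cite{BrKa}. Since $b_1/b=1+b_1/n$, the bound \eqref{eq:pointwise} allows us to write, for any $M>1$,
$$
g=g_0+WR \,,\qquad g_0:=g\,\1_{\{1/M\leq R\leq M\}} \,,\qquad 0\leq W\lesssim R^{b_1/n}\,\1_{\{R\notin[1/M,M]\}} \,.
$$
Here $g_0\in L^1\cap L^\infty$, and $\|W\|_n\to0$ as $M\to\infty$. For $n'<r<\infty$ it follows from \eqref{eq:green} and H\"older's inequality that $Gg_0\in L^r$ and that $h\mapsto G(Wh)$ has norm at most $C_r\|W\|_n$ on $L^r$.

Since $b>1$, we can fix $\eta>0$ with $b_1-\eta>n'$. We choose $M$ so large that the above norm is at most $\frac12$ for $r=b_1$ and for $r=b_1\pm\eta$. The equation $R=Gg_0+G(WR)$ shows that $R=\sum_{i\geq0}(GW)^iGg_0$ in $L^{b_1}$, and this series also converges in $L^{b_1\pm\eta}$. Thus $R\in L^{b_1\pm\eta}$. Since $\sigma(E_j)\lesssim\int_{E_j}R^{b_1}\,d\mu$ by \eqref{eq:pointwise}, we obtain \eqref{eq:decay}.

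\medskip

\emph{Step 3.} Let $A$ be measurable and $h_j:=g\,\1_{A\cap E_j}$. By \eqref{eq:pointwise} we have $g\1_A=\sum_jh_j$ and $h_j\lesssim2^{jb_1/b}$. Lemma \ref{potential}(a) with $\ell=1$, $r=b$ and a constant $w$ gives
$$
Gh_j\lesssim2^j\,\sigma(A\cap E_j)^{1/n} \,.
$$
Since $2^j\leq R$ on $E_j$, Lemma \ref{potential}(b) yields $Gh_j\lesssim\sigma(A\cap E_j)^{1/n}R$ on $X$. Using \eqref{eq:decay}, we conclude that
$$
G(g\1_A)\lesssim\sigma(A)^{1/(2n)}\sum_{j\in\Z}\sigma(E_j)^{1/(2n)}\,R\lesssim\sigma(A)^{1/(2n)}\,Gg \,.
$$
Finally, we apply the positivity preserving operator $L^{-(k-1)}$ and obtain $T(g\1_A)\lesssim\sigma(A)^{1/(2n)}\,Tg$. This is the second bound in \eqref{eq:regular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{regularsemigroup} and the compactness assumption, Lemma \ref{global} applies to $T$. The theorem follows by homogeneity.
\end{proof}

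\section{Proof of Theorem \ref{main3}}

We recall from \cite{Fo,VaSaCo} that the heat semigroup on $\G$ is a symmetric Markov semigroup. It is given by convolution with kernels $k_t\in L^1\cap L^\infty$ which satisfy $k_t(x)=t^{-d/2}k_1(\delta_{t^{-1/2}}x)$, where $\delta_\lambda$ denotes the dilations of $\G$. In particular, \eqref{eq:ultra} holds. Left translations and $L^p$-normalized dilations are symmetries of \eqref{eq:hls}. Let $T$ be the positive multiple of $L^{-s/2}$ that has norm one from $L^p$ to $L^q$.

The following compactness statement is of a standard type. Its proof is based on the argument of Lieb \cite{L}, with a refined inequality in place of rearrangement, as in \cite{FrLi}.

\begin{lemma}\label{compact}
Let $\|h_i\|_p=1$ and $\|Th_i\|_q\to1$. Then, after left translations and dilations, a subsequence of $(h_i)$ converges in $L^p(\G)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} For $h\in L^p$ let
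$$
h^*:=\sup_{t>0}|e^{-tL}h| \,,\qquad [h]:=\sup_{t>0}t^{d/(2p)}\|e^{-tL}h\|_\infty \,.
$$
As in Lemma \ref{potential}(a), we have $|Th|\lesssim(h^*)^{p/q}[h]^{1-p/q}$. Since $\|h^*\|_p\lesssim\|h\|_p$ by Stein's maximal theorem \cite{Ste}, it follows that $[h_i]\gtrsim1$. After a translation and a dilation we may thus assume that $|e^{-L}h_i|\gtrsim1$ at the identity of $\G$. As $k_1\in L^{p'}$, a subsequence of $(h_i)$ converges weakly in $L^p$ to some $h\neq0$.

\medskip

\emph{Step 2.} We show that, along a subsequence, $Th_i\to Th$ and $h_i\to h$ almost everywhere. We split the integral defining $T$ at $t=\tau$. The part with $t<\tau$ has norm $\mathcal O(\tau^{s/2})$ on $L^p$. The part with $t>\tau$ is convolution with a function in $L^{p'}$, because $s<d/p$, and so it turns weak convergence into pointwise convergence. Since $\tau$ is arbitrary, $Th_i\to Th$ locally in measure.

The functions $g_i:=|Th_i|^{q-2}Th_i$ lie in the unit ball of $L^{q'}$, and we may assume that they converge weakly. Since $s<d/q'$, the same argument shows that $(Tg_i)$ converges locally in measure. Moreover, $\|Tg_i\|_{p'}\leq1$ and $\int h_i\,Tg_i\,d\mu\to1$. By uniform convexity,
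$$
\big\||h_i|^{p-2}h_i-Tg_i\big\|_{p'}\to0 \,.
$$
Thus a subsequence of $(h_i)$ converges almost everywhere, necessarily to $h$.

\medskip

\emph{Step 3.} Let $x:=\|h\|_p^p\in(0,1]$. By the Br\'ezis--Lieb lemma \cite{BrLi0}, $\|h_i-h\|_p^p\to1-x$ and
$$
1=\|Th\|_q^q+\lim_{i\to\infty}\|T(h_i-h)\|_q^q\leq x^{q/p}+(1-x)^{q/p} \,.
$$
Since $q>p$, this forces $x=1$, and so $h_i\to h$ in $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Lemma \ref{compact}, we can apply Theorem \ref{main2} with $h=L^{s/2}u$. Haar measure on $\G$ has no atoms, so by Remark \ref{optimality} the exponent $\max\{2,p,\beta\}$ is best possible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AiBo} A. S. Aiken, B. Borquez, \emph{Quantitative stability for fractional Yamabe minimizers}. Preprint (2026), arXiv:2609.00324.

\bibitem{AkCaMa} K. Akutagawa, G. Carron, R. Mazzeo, \emph{The Yamabe problem on stratified spaces}. Geom. Funct. Anal. \textbf{24} (2014), 1039--1079.

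\bibitem{AnKoRaWe} J. H. Andrade, T. K\"onig, J. Ratzkin, J. Wei, \emph{Quantitative stability of the total $Q$-curvature near minimizing metrics}. Preprint (2024).

\bibitem{BaCaLi} K. Ball, E. A. Carlen, E. H. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}. Invent. Math. \textbf{115} (1994), 463--482.

\bibitem{BiEg} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}. J. Funct. Anal. \textbf{100} (1991), 18--24.

\bibitem{BiMi} E. Bierstone, P. D. Milman, \emph{Semianalytic and subanalytic sets}. Publ. Math. IH\'ES \textbf{67} (1988), 5--42.

\bibitem{BoRi} J. Bochnak, J.-J. Risler, \emph{Sur les exposants de \L ojasiewicz}. Comment. Math. Helv. \textbf{50} (1975), 493--507.

\bibitem{BoCaVa} B. Borquez, R. Caju, H. Van Den Bosch, \emph{Quantitative stability for Yamabe minimizers on manifolds with boundary}. Preprint (2025).

\bibitem{BrKa} H. Br\'ezis, T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}. J. Math. Pures Appl. \textbf{58} (1979), 137--151.

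\bibitem{BrLi0} H. Br\'ezis, E. H. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}. Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

\bibitem{BrLi} H. Br\'ezis, E. H. Lieb, \emph{Sobolev inequalities with remainder terms}. J. Funct. Anal. \textbf{62} (1985), 73--86.

\bibitem{Ca} E. A. Carlen, \emph{Duality and stability for functional inequalities}. Ann. Fac. Sci. Toulouse Math. \textbf{26} (2017), 319--350.

\bibitem{ChFrWe} S. Chen, R. L. Frank, T. Weth, \emph{Remainder terms in the fractional Sobolev inequality}. Indiana Univ. Math. J. \textbf{62} (2013), 1381--1397.

\bibitem{ChEnSp} O. Chodosh, M. Engelstein, L. Spolaor, \emph{The Riemannian quantitative isoperimetric inequality}. J. Eur. Math. Soc. \textbf{25} (2023), 1711--1741.

\bibitem{ChMcSe} B. Choi, R. J. McCann, C. Seis, \emph{Asymptotics near extinction for nonlinear fast diffusion on a bounded domain}. arXiv:2202.02769.

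\bibitem{EnNeSp} M. Engelstein, R. Neumayer, L. Spolaor, \emph{Quantitative stability for minimizing Yamabe metrics}. Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022), 395--414.

\bibitem{FeSi} E. Feireisl, F. Simondon, \emph{Convergence for semilinear degenerate parabolic equations in several space dimensions}. J. Dynam. Differential Equations \textbf{12} (2000), 647--673.

\bibitem{FiZh} A. Figalli, Y. R.-Y. Zhang, \emph{Sharp gradient stability for the Sobolev inequality}. Duke Math. J. \textbf{171} (2022), 2407--2459.

\bibitem{Fo} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}. Ark. Mat. \textbf{13} (1975), 161--207.

\bibitem{Fr} R. L. Frank, \emph{Degenerate stability of some Sobolev inequalities}. Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{39} (2022), 1459--1484.

\bibitem{FrLi} R. L. Frank, E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}. Ann. of Math. \textbf{176} (2012), 349--381.

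\bibitem{GaVa} N. Garofalo, D. Vassilev, \emph{Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups}. Math. Ann. \textbf{318} (2000), 453--516.

\bibitem{He} L. I. Hedberg, \emph{On certain convolution inequalities}. Proc. Amer. Math. Soc. \textbf{36} (1972), 505--510.

\bibitem{JeLe0} D. Jerison, J. M. Lee, \emph{The Yamabe problem on CR manifolds}. J. Differential Geom. \textbf{25} (1987), 167--197.

\bibitem{JeLe} D. Jerison, J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}. J. Amer. Math. Soc. \textbf{1} (1988), 1--13.

\bibitem{L} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}. Ann. of Math. \textbf{118} (1983), 349--374.

\bibitem{LiYu} R. Lin, B. Yu, \emph{Quantitative stability for minimizing Yamabe metrics with minimal boundary}. Preprint (2026), arXiv:2605.17191.

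\bibitem{LiZh} H. Liu, A. Zhang, \emph{Remainder terms for several inequalities on some groups of Heisenberg-type}. Sci. China Math. \textbf{58} (2015), 2565--2580.

\bibitem{Lo} A. Loiudice, \emph{Improved Sobolev inequalities on the Heisenberg group}. Nonlinear Anal. \textbf{62} (2005), 953--962.

\bibitem{NoPa} F. Nobili, D. Parise, \emph{Quantitative stability of Sobolev inequalities on compact Riemannian manifolds}. arXiv:2405.15966.

\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}. Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{So} P. Souplet, \emph{The proof of the Lane--Emden conjecture in four space dimensions}. Adv. Math. \textbf{221} (2009), 1409--1427.

\bibitem{St} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}. Ann. Inst. Fourier \textbf{15} (1965), 189--257.

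\bibitem{Ste} E. M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}. Princeton University Press, 1970.

\bibitem{Va} N. Th. Varopoulos, \emph{Hardy--Littlewood theory for semigroups}. J. Funct. Anal. \textbf{63} (1985), 240--260.

\bibitem{VaSaCo} N. Th. Varopoulos, L. Saloff-Coste, T. Coulhon, \emph{Analysis and geometry on groups}. Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
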